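\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\def\CC{\mathbb C}\def\RR{\mathbb R}\def\ZZ{\mathbb Z}\def\HH{\mathbb H}
\def\Vol{\mathrm{Vol}}\def\Tr{\mathrm{Trace}}
\def\PSL{\mathrm{PSL}(2;\CC)}\def\SL{\mathrm{SL}(2;\CC)}
\def\I{\sqrt{-1}}\def\Re{\mathrm{Re}\,}\def\Im{\mathrm{Im}\,}

\title{Volume rigidity for representations of cone manifolds and the range of the generalized Bonahon-Wong-Yang volume conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Pandey and Wong conjectured that quantum invariants of surface diffeomorphisms grow at the rate of the volume of a hyperbolic cone manifold. In the saddle point picture, this presupposes that the cone structure has the largest volume among all representations with the same meridians. We prove this for every hyperbolic cone $3$-manifold that is singular along a link with cone angles at most $\pi$, extending the Gromov-Thurston-Goldman volume rigidity theorem. The bound $\pi$ is sharp, and the conjecture is false if larger angles are allowed. For all once-punctured torus bundles and all cone angles below $2\pi$, we prove that the monodromy triangulation is geometric and gives the unique solution of the gluing equations of largest volume.
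\end{abstract}

\tableofcontents

\section{Introduction}

Let $\varphi$ be a pseudo-Anosov diffeomorphism of a punctured surface $\Sigma$, with mapping torus $M_\varphi$, and let $q=e^{2\pi\I/n}$ with $n$ odd. A generic $\varphi$-invariant $\SL$-character $\chi$ of $\Sigma$, together with $\varphi$-invariant puncture weights $p_v$, determines an irreducible representation of the Kauffman bracket skein algebra of $\Sigma$ that is isomorphic to its pull-back by $\varphi$. Bonahon, Wong and Yang \cite{BWY1} normalize the isomorphism $\Lambda^q_{\varphi,\chi,p}$ by $|\det|=1$ and conjecture that its trace grows at the rate of the hyperbolic volume of $M_\varphi$.

Pandey and Wong \cite{PW} let the puncture weights move with $n$. Let $\mu_v$ be a loop around the puncture $v$, write $\Tr\,\chi(\mu_v)=-e^{h_v}-e^{-h_v}$, and choose integers $m_v=m_v^{(n)}$ with $|m_v|\le\frac{n-1}2$ such that $m_v/n$ converges. Put
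\begin{equation}\label{weights}
p_v=2\cosh\frac{h_v+2\pi m_v\I}{n},\qquad \theta_v=\Big|\lim_{n\to\infty}\frac{4\pi m_v}{n}\Big|\in[0,2\pi].
\end{equation}

\begin{conjecture}[Conjecture 1.2, \cite{PW}]\label{conj}
If $M_\varphi$ has a hyperbolic cone structure $M_{\varphi,\theta}$ with angle $\theta_v$ along each $\mu_v$, then
$$\lim_{\substack{n\to\infty\\ n\text{ odd}}}\frac{4\pi}{n}\ln\big|\Tr\,\Lambda^q_{\varphi,\chi,p}\big|=\Vol(M_{\varphi,\theta}).$$
\end{conjecture}

For the figure eight knot complement, this is proved in \cite{BWY2} for $m_v=0$ and in \cite{PW} for all angles below $2\pi$. In that example the trace is a product of two one-variable sums and there are very few saddle points. In general the trace is a state sum over an ideal triangulation \cite{BWY1,GY}. Its saddle points are solutions of the gluing equations with meridian holonomies $e^{\pm\I\theta_v}$, and the height of a saddle point is the volume of the corresponding representation. So a classical question lies behind Conjecture \ref{conj} and the other volume conjectures with cone angles: \emph{does the cone structure have the largest volume among all representations with the same meridians?}

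For the complete structure, the answer is the volume rigidity theorem of Gromov, Thurston and Goldman; see \cite{Du,Fr,FK}. The angles $2\pi/k$ reduce to it by passing to a finite cover. The proofs use the fact that the holonomy group is a lattice, whereas the holonomy group of a cone manifold is usually not discrete. The rigidity theorems of Hodgson-Kerckhoff \cite{HK} and Weiss \cite{We} concern nearby representations, and that of Kojima \cite{Ko} compares two cone structures. Our main result answers the question for arbitrary representations. In it, angle $0$ means a cusp.

\begin{theorem}\label{main}
Let $M$ be the complement of a link in a closed oriented $3$-manifold, with meridians $\mu_i$, and let $g$ be a hyperbolic cone metric on $M$ with angles $\theta_i\in[0,\pi]$. Let $\rho:\pi_1(M)\to\PSL$ be a representation such that, whenever $\theta_i>0$, $\rho(\mu_i)$ is a rotation through an angle in $[\theta_i,\pi]$. Then
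$$|\Vol(\rho)|\le\Vol(M,g).$$
If all $\theta_i$ are positive, equality holds if and only if $\rho$ is conjugate in $\mathrm{Isom}(\HH^3)$ to the holonomy of $g$.
\end{theorem}

Let $D$ be the Bloch-Wigner dilogarithm.

\begin{corollary}\label{cor}
For every ideal triangulation of $M$, every solution $(z_j)$ of the gluing equations with meridian holonomies $e^{\pm\I\theta_i}$ satisfies $\sum_jD(z_j)\le\Vol(M,g)$.
\end{corollary}

The bound $\pi$ cannot be raised, either in Theorem \ref{main} or in Conjecture \ref{conj}.

\begin{theorem}\label{false}
In every genus at least $2$ there is a pseudo-Anosov diffeomorphism $\varphi$ of a twice-punctured surface such that, for all small $s>0$:
\begin{enumerate}[(1)]
\item $M_\varphi$ has hyperbolic cone structures with angles $(\pi-s,\pi-s)$ and $(\pi+s,\pi+s)$. The meridians have conjugate holonomies in the two structures, and the first has the larger volume.
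\item Conjecture \ref{conj} fails for at least one of these two pairs of angles.
\end{enumerate}
\end{theorem}

For the once-punctured torus, the elliptic involution halves the cone angle, and the whole range studied in \cite{PW} survives. The next theorem extends the geometric triangulation of \cite[Lemma 4.1]{PW} to every monodromy and shows that it dominates all other solutions. Periodic edge weight systems are recalled in Section \ref{torus}.

\begin{theorem}\label{bundles}
Let $\varphi$ be a pseudo-Anosov diffeomorphism of the once-punctured torus, and let $\theta=2\eta\in(0,2\pi)$.
\begin{enumerate}[(1)]
\item The monodromy triangulation of $M_\varphi$ is realized by positively oriented ideal tetrahedra whose union completes to a hyperbolic cone manifold $M_{\varphi,\theta}$.
\item Every periodic edge weight system whose three weights have product $e^{\I\eta}$ satisfies $\sum_jD(z_j)\le\Vol(M_{\varphi,\theta})$, with equality only for the system of (1).
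\end{enumerate}
\end{theorem}

The existence of these cone structures is due to Heusener, Porti and Su\'arez \cite{HPS}. Part (1) was proved by Gu\'eritaud \cite{Gu} at $\theta=0$, and Danciger \cite{Da} studied the triangulation near the collapse at $2\pi$.

We do not prove Conjecture \ref{conj} in the ranges that remain. The results above settle the comparison between saddle points. The estimate of the state sum itself, in particular near degenerate tetrahedra, is a separate problem. It is not a formality, since for toroidal manifolds quantum invariants can outgrow every representation volume \cite{KMW}.

Theorem \ref{main} follows from a pointwise statement. If a linear map $A$ has singular values $\ell_1,\ell_2,\ell_3$, put $\sigma_2(A)=\ell_1\ell_2+\ell_2\ell_3+\ell_3\ell_1$. Then $A$ multiplies areas by at most $\sigma_2(A)$, and
\begin{equation}\label{amgm}
|\det A|\le(\sigma_2(A)/3)^{3/2}.
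\end{equation}

\begin{theorem}\label{maps}
Let $g$ be a cone metric on $M$, hyperbolic near the link, with angles $\theta_i\in(0,\pi]$ and scalar curvature at least $-2\kappa$, where $\kappa>0$. Let $\rho$ be as in Theorem \ref{main}. For every $\epsilon>0$ there is a smooth $\rho$-equivariant map $f:\widetilde M\to\HH^3$ with $\sigma_2(df)\le\kappa+\epsilon$ everywhere.
\end{theorem}

We obtain $f$ by moving a graph by mean curvature while slowly expanding the target. Graphical mean curvature flow in higher codimension was developed by Wang \cite{Wa} and Tsui-Wang \cite{TW}. Convex functions of the Gauss map are used in \cite{XY}, and time-dependent ambient metrics in \cite{LTW}. The observation used here is that in dimension three, where the Jordan angles of the graph add up to $\pi/2$, the evolution of their sum sees only the scalar curvature of the domain. For an empty link and a lattice, the volume inequality that results from Theorem \ref{maps} is known from Perelman's work; see \cite{AST}.

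\section*{Plan of this paper}
Section \ref{prelim} fixes notation for cone metrics, volumes of representations and the flow. In Section \ref{evolution} we compute the evolution of the Jordan angles, and in Section \ref{analysis} we construct the flow on a cone manifold. Theorems \ref{maps} and \ref{main} are proved in Section \ref{rigidity}, Theorem \ref{bundles} in Section \ref{torus}, and Theorem \ref{false} in Section \ref{large}.

\section{Preliminary}\label{prelim}
\subsection{Cone metrics}
Let $K$ be a link in a closed connected oriented $3$-manifold, and let $M$ be its complement. A \emph{cone metric} is a smooth metric $g$ on $M$ with the following form at each end. Near a component of angle $\theta>0$, it is the quotient by a screw motion of
$$dr^2+\sinh^2r\,d\vartheta^2+\cosh^2r\,dz^2,\qquad \vartheta\in\RR/\theta\ZZ,$$
where the $\vartheta$-circle is the meridian. Near a component of angle $0$, it is a hyperbolic cusp. We write $R$ for the scalar curvature.

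\subsection{Volume of a representation}
Let $\rho:\pi_1(M)\to\PSL$. Each peripheral subgroup fixes a point of $\HH^3\cup\partial\HH^3$. Take a piecewise smooth equivariant map $\widetilde M\to\HH^3$ that on each end is the geodesic cone to such a point. The integral over $M$ of the pulled back volume form does not depend on the choices, and is denoted $\Vol(\rho)$. If $\rho$ comes from a solution $(z_j)$ of the gluing equations, then $\Vol(\rho)=\sum_jD(z_j)$. See \cite{Du,Fr} for both facts. In particular, Corollary \ref{cor} follows from Theorem \ref{main}.

\begin{lemma}\label{cone}
Let $M_0\subset M$ be a compact core and $f:\widetilde M_0\to\HH^3$ a smooth equivariant map. Then
$$\Big|\Vol(\rho)-\int_{M_0}f^*dV\Big|\le\tfrac12\,\mathrm{Area}(f|_{\partial M_0}).$$
\end{lemma}
\begin{proof}
Extend $f$ by coning. The cone over an area element $dA$ has volume at most $\frac12dA$, because $\int_0^d\sinh^2t\,dt\le\frac12\sinh^2d$ and $\int_0^\infty e^{-2t}dt=\frac12$.
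\end{proof}

The tori around $K$ have arbitrarily small area. Hence $\Vol(\rho)=\int_Mf^*dV$ for every equivariant $f$ with $\sigma_2(df)$ bounded. In particular, the holonomy of a hyperbolic cone metric $g$ has volume $\Vol(M,g)$.

\subsection{Graphical mean curvature flow}
Let $a(t)>0$, let $f(\cdot,t)$ be equivariant maps, and put $u=a\,df$. The graph $\Gamma_t$ of $f$ in the product metric $g+a^2g_{\HH^3}$ has induced metric $G_{ij}=g_{ij}+\langle u_i,u_j\rangle$. Up to reparametrization, it moves by its mean curvature vector $H$ when
\begin{equation}\label{flow}
\partial_tf=G^{ij}\nabla_i\nabla_jf.
\end{equation}
Here $\nabla$ is defined by $g$ and $g_{\HH^3}$. On functions, the operator
$$L=\partial_t-G^{ij}\nabla_i\nabla_j$$
is the normal time derivative minus the Laplacian of $\Gamma_t$.

Let $\lambda_1\ge\lambda_2\ge\lambda_3\ge0$ be the singular values of $u$. The \emph{Jordan angles} are $\phi_k=\arctan\lambda_k$. We write
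$$c_k=\cos\phi_k,\qquad s_k=\sin\phi_k,\qquad \Theta=\phi_1+\phi_2+\phi_3.$$
Since $\cos\Theta=c_1c_2c_3(1-\sigma_2(u))$,
\begin{equation}\label{theta}
\Theta<\pi/2\quad\Longrightarrow\quad\sigma_2(df)<a^{-2}.
\end{equation}
If $d\mu$ is the volume element of $G$, the first variation formula gives, for compactly supported $\Psi$,
\begin{equation}\label{firstvar}
\frac d{dt}\int\Psi\,d\mu=\int\Big(L\Psi-|H|^2\Psi+\frac{\dot a}a\sum_ks_k^2\,\Psi\Big)d\mu.
\end{equation}

\section{Evolution of the Jordan angles}\label{evolution}

At a given point, choose orthonormal frames $e_k$ and $\varepsilon_k$ with $u(e_k)=\lambda_k\varepsilon_k$. Let $\sec_{kl}$ be the sectional curvature of $g$ on $e_k\wedge e_l$. Let $X^j$ be the matrix of $\nabla_ju$, so that $X^j_{kl}=\langle\nabla_ju_l,\varepsilon_k\rangle$.

\begin{proposition}\label{evol}
Let $f$ solve \eqref{flow}, let $\psi$ be a smooth even function on $(-\frac\pi2,\frac\pi2)$, and let $\Psi=\sum_k\psi(\phi_k)$. Write $\psi'_k=\psi'(\phi_k)$ and $\psi''_k=\psi''(\phi_k)$. Then
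$$L\Psi=Z-\sum_jc_j^2\,Q(X^j),$$
where
\begin{align*}
Z&=\sum_k\psi'_ks_kc_k\Big(\frac{\dot a}a-\sum_{l\ne k}\big(a^{-2}s_l^2+\sec_{kl}c_l^2\big)\Big),\\
Q(X)&=\sum_k\psi''_kc_k^4X_{kk}^2
+\frac12\sum_{k<l}c_k^2c_l^2\Big[\frac{\psi'_k-\psi'_l}{\tan(\phi_k-\phi_l)}(X_{kl}+X_{lk})^2+\frac{\psi'_k+\psi'_l}{\tan(\phi_k+\phi_l)}(X_{kl}-X_{lk})^2\Big],
\end{align*}
and quotients $0/0$ are read as limits. At a point where $\phi_2>0$, the function $\Theta$ is touched from below by a smooth function that satisfies the same formula at that point, with $\psi'=1$ and $\psi''=0$.
\end{proposition}
\begin{proof}
Differentiate \eqref{flow} and commute derivatives. Since $\nabla u$ is symmetric, $\nabla_kG^{lj}=-c_l^2c_j^2(\lambda_lX^j_{lk}+\lambda_jX^l_{jk})$, and we get
\begin{equation}\label{Lu}
\langle Lu_k,\varepsilon_k\rangle=\lambda_k\Big(\frac{\dot a}a-\sum_{l\ne k}c_l^2\big(a^{-2}\lambda_l^2+\sec_{kl}\big)\Big)-2\sum_{j,l}c_j^2c_l^2\lambda_lX^j_{lk}X^j_{kl}.
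\end{equation}
Put $F=\psi\circ\arctan$, so that $F'_k=\psi'_kc_k^2$ and $F''_k=(\psi''_k-2\lambda_k\psi'_k)c_k^4$. The function $\Psi=\sum F(\lambda_k)$ is smooth in the matrix $u$. Second order perturbation theory for singular values gives its Hessian:
$$\Psi''(X,X)=\sum_kF''_kX_{kk}^2+\frac12\sum_{k<l}\Big[\frac{F'_k-F'_l}{\lambda_k-\lambda_l}(X_{kl}+X_{lk})^2+\frac{F'_k+F'_l}{\lambda_k+\lambda_l}(X_{kl}-X_{lk})^2\Big].$$
By the chain rule, $L\Psi=\sum_kF'_k\langle Lu_k,\varepsilon_k\rangle-\sum_jc_j^2\Psi''(X^j,X^j)$. The first term of \eqref{Lu} contributes $Z$, and what remains has the stated form with
$$Q(X)=\Psi''(X,X)+2\sum_{k,l}\psi'_kc_k^2c_l^2\lambda_lX_{lk}X_{kl}.$$
The diagonal terms add up to $\psi''_kc_k^4X_{kk}^2$. For $k<l$, the coefficient of $\frac12c_k^2c_l^2(X_{kl}\pm X_{lk})^2$ is
$$\frac{\psi'_k(1+\lambda_l^2)\mp\psi'_l(1+\lambda_k^2)}{\lambda_k\mp\lambda_l}\pm(\psi'_k\lambda_l+\psi'_l\lambda_k)=(\psi'_k\mp\psi'_l)\frac{1\pm\lambda_k\lambda_l}{\lambda_k\mp\lambda_l}.$$
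This proves the formula.

If $\phi_2>0$, then $\lambda_k+\lambda_l>0$ for $k\ne l$. By the inverse function theorem, matrices near $\mathrm{diag}(\lambda_k)$ factor smoothly as $PS$, with $P$ a rotation near the identity and $S$ symmetric. The function $\Tr\arctan S$ is smooth and invariant under small rotations of the frames. It is at most $\Theta$, with equality at the given point. The computation above applies to it with $F=\arctan$.
\end{proof}

The following consequences are the ones we need. Part (1) is the inequality of Tsui and Wang \cite{TW} for area-decreasing maps.

\begin{corollary}\label{ineq}
Suppose that $\Theta\le\pi/2$, and that $|\dot a/a|$, $a^{\pm1}$ and the curvature of $g$ are bounded.
\begin{enumerate}[(1)]
\item The function $\Psi=-\log(c_1c_2c_3)$ satisfies $L\Psi\le C$. If domain and target are flat, $a=1$ and $\Theta\le\pi/2-\delta$, then $L\Psi\le-c(\delta)|\nabla df|^2$ with $c(\delta)>0$.
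\item The function $\Psi=\sum\phi_k^2$ satisfies $L\Psi\le C-c\,\mathbf 1_{\{\phi_1\le\pi/5\}}|\nabla df|^2$ with $c>0$.
\item For $\psi'=1$ and $\psi''=0$ we have $Q\ge0$, and where $\Theta=\pi/2$,
\begin{equation}\label{key}
Z=c_1c_2c_3\Big(\frac{2\dot a}a-\frac1{a^2}-\frac R2\Big).
\end{equation}
\end{enumerate}
\end{corollary}
\begin{proof}
Since $\phi_k+\phi_l\le\pi/2$, all coefficients of $Q$ are nonnegative in the three cases. In (1) we have $\psi'=\tan$, so $\psi'_ks_kc_k\le1$, and the two quotients in $Q$ are $1\pm\lambda_k\lambda_l$. In the flat case $Z=0$. In (2) the coefficients of $Q$ are bounded below where $\phi_1\le\pi/5$.

For (3), pairing the terms $(k,l)$ and $(l,k)$ gives
$$Z=\frac{\dot a}a\sum_ks_kc_k-\sum_{k<l}\sin(\phi_k+\phi_l)\big(a^{-2}s_ks_l+\sec_{kl}c_kc_l\big).$$
Let $\Theta=\pi/2$ and let $m$ denote the third index. Then $\sin(\phi_k+\phi_l)=c_m$, $\sum s_kc_k=2c_1c_2c_3$ and $\sum_{k<l}s_ks_lc_m=c_1c_2c_3$. Finally, $\sum_{k<l}\sec_{kl}=R/2$.
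\end{proof}

\section{The flow near the singular locus}\label{analysis}

In this section $g$ and $\rho$ are as in Theorem \ref{maps}, and $a(t)$ is smooth and positive on $[0,\infty)$. Along a component of angle $\pi$, the meridian maps to a half-turn. We fill in these components and treat $M$ as an orbifold there, working in local double covers. So from now until the end of Section \ref{rigidity}, all components of $K$ have angle less than $\pi$. Let $r$ be a smooth positive function on $M$ that equals the distance to $K$ near $K$.

\subsection{Function spaces}
Consider a component with cone angle $\theta$, whose meridian maps to a rotation through $\beta\in[\theta,\pi]$. The peripheral group preserves the axis of this rotation, and either translates along it or fixes a point on it. So there is an equivariant map from the tube to the axis that is an affine function of $z$. Extend these maps to a smooth equivariant map $f_0$. All covariant derivatives of $df_0$ are bounded.

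Let $E=f_0^*T\HH^3$, with connection $\nabla$. Near $K$ it is flat and locally splits as $\RR\oplus\CC$, and the meridian acts on $\CC$ by $e^{\I\beta}$. On the flat cone $C_\theta$ of angle $\theta$, the homogeneous harmonic sections that are bounded near the vertex are spanned by the functions $r^{|\nu|}e^{\I\nu\vartheta}$, where
$$\nu\theta\in2\pi\ZZ\ \text{ for the summand }\RR,\qquad \nu\theta\in\beta+2\pi\ZZ\ \text{ for the summand }\CC.$$
Since $\theta\le\beta\le\pi$ and $\theta<\pi$, the only exponents with $|\nu|\le1$ are $\nu=0$ and, if $\beta=\theta$, $\nu=1$. This is where the angle hypothesis enters, as it does in \cite{We}. Fix $\gamma\in(0,1)$ such that no $|\nu|$ lies in $(1,1+\gamma]$, for any component.

Fix a small $c>0$, and consider the cylinders $B(x,cr(x))\times([t-r(x)^2,t]\cap[0,T])$. For a tensor $w$, let $|w|_s$ be the supremum over these cylinders of $r(x)^{-s}$ times the parabolic $C^\gamma$ norm of $w$, with distances measured in units of $r(x)$. For a section $\xi$ of $E$, put
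$$\|\xi\|=\sup(|\xi|+|\nabla\xi|)+|\nabla^2\xi|_{\gamma-1}+|\partial_t\xi|_{\gamma-1}.$$

Suppose that $|\xi|+|\nabla\xi|\le N$ and $|\nabla^2\xi|+|\partial_t\xi|\le Nr^{\gamma-1}$. Integration along radii shows that $\xi$ and $\nabla\xi$ have limits on $K$, the latter with error $O(Nr^\gamma)$. Integration along small meridians shows that the limits are invariant under holonomy. So the $1$-jet of $\xi$ at a point of $K\times[0,T]$ is that of a section
$$\ell=\big(b_0+b_1z,\ b_2re^{\I\vartheta}\big),\qquad b_2=0\text{ unless }\beta=\theta.$$
Comparing nearby points through the region $r\approx d$, we find that within parabolic distance $d$ of that point,
\begin{equation}\label{jet}
|\xi-\ell|+d\,|\nabla\xi-\nabla\ell|\le CNd^{1+\gamma}.
\end{equation}

Write $f=\exp_{f_0}\xi$. Then \eqref{flow} becomes
\begin{equation}\label{xi}
\partial_t\xi=G^{ij}\nabla_i\nabla_j\xi+B,
\end{equation}
where $G^{ij}$ and $B$ are smooth functions of $\xi$, $\nabla\xi$, $df_0$ and $\nabla df_0$.

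Call a symmetric tensor $A^{ij}$ \emph{admissible} if it is uniformly positive, $|A|_0<\infty$, and near $K$
$$A=A_\perp(z,t)\,\big(\partial_r^2+r^{-2}\partial_\vartheta^2\big)+A_\parallel(z,t)\,\partial_z^2+O(r^\gamma)$$
as a tensor, with $A_\perp$ and $A_\parallel$ continuous. If $\|\xi\|<\infty$, then $G^{ij}$ is admissible, because its limit on $K$ is invariant under a rotation through $\theta\in(0,\pi)$. We write $L_A=\partial_t-A^{ij}\nabla_i\nabla_j$.

\begin{lemma}\label{max}
Let $A$ be admissible, and let $w$ be a bounded continuous function on $M\times[0,T]$ with $w(\cdot,0)\le0$. Suppose that at each point where $w>0$, it is touched from below by a $C^2$ function $\tilde w$ with $L_A\tilde w\le0$ at that point. Then $w\le0$.
\end{lemma}
\begin{proof}
Let $b\ge0$ be smooth and equal to $\log\log(1/r)$ near $K$. There $L_Ab=A_\perp(r\log r)^{-2}+O(r^{\gamma-2})$, so $L_Ab>-C$ on $M$. For $\epsilon>0$, the function $w-\epsilon(b+Ct)$ attains its maximum, and the hypothesis rules out a positive one. Let $\epsilon\to0$.
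\end{proof}

\subsection{Short time existence}

\begin{lemma}\label{linliou}
Let $\xi$ be a section of the flat bundle $\RR\oplus\CC$ over $(C_\theta\smallsetminus\{0\})\times\RR\times(-\infty,0]$ that solves $\partial_t\xi=A_\perp\Delta_{C_\theta}\xi+A_\parallel\partial_z^2\xi$, with positive constants $A_\perp,A_\parallel$. Suppose that $|\xi|+d|\nabla\xi|\le Cd^{1+\gamma}$ on the parabolic ball of radius $d$ about the origin, for all $d\ge1$. Then $\nabla^2\xi=0$.
\end{lemma}
\begin{proof}
Since $\nabla\xi$ is locally bounded, $\xi$ is a weak solution across the axis, and so are its difference quotients in $z$ and $t$. The norm of a weak solution is a weak subsolution, and $C_\theta\times\RR$ is bi-Lipschitz to $\RR^3$. The energy inequality and Moser's local bound therefore give $|\partial_z^2\xi|+|\partial_t\xi|\le Cd^{\gamma-1}$ on the ball of radius $d$. Letting $d\to\infty$, we get $\xi=\xi_0+z\xi_1$, where $\xi_0$ and $\xi_1$ are harmonic on $C_\theta$, bounded near the vertex, and of growth $O(r^{1+\gamma})$ and $O(r^\gamma)$. By Fourier expansion and the choice of $\gamma$, $\xi_1$ is constant and $\xi_0$ is affine.
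\end{proof}

\begin{proposition}\label{linear}
Let $A$ be admissible on $[0,T_0]$ and let $T\le T_0$. If $|w|_{\gamma-1}<\infty$, there is a unique $\xi$ with $\|\xi\|<\infty$, $\xi(\cdot,0)=0$ and $L_A\xi=w$ on $[0,T]$. It satisfies $\|\xi\|\le C|w|_{\gamma-1}$, with $C$ independent of $T$.
\end{proposition}
\begin{proof}
\emph{The estimate.} We use Simon's scaling method \cite{Si}. We have $L_A|\xi|\le|w|$ where $\xi\ne0$. For suitable constants, $h=C_1(1+t)-C_2r^{1+\gamma}$ is positive and $L_Ah\ge r^{\gamma-1}$. So Lemma \ref{max} gives $\sup|\xi|\le C|w|_{\gamma-1}$. Put $N(\xi)=\sup r^{1-\gamma}|\nabla^2\xi|$. Apply the Schauder estimate on each cylinder to $\xi$ minus an affine approximation. This gives $\|\xi\|\le C(N(\xi)+|w|_{\gamma-1})$, so it is enough to bound $N(\xi)$.

If there is no bound, there are $\xi_k$ with $N(\xi_k)=1$ and $|w_k|_{\gamma-1}\to0$. Choose $(x_k,t_k)$ at which $r^{1-\gamma}|\nabla^2\xi_k|\ge\frac12$. Since $\xi_k\to0$ uniformly, $r_k=r(x_k)\to0$. Let $\ell_k$ be the jet of $\xi_k$ at time $t_k$ at the point of $K$ nearest to $x_k$. Dilate parabolically by $1/r_k$ about that point, and consider $r_k^{-1-\gamma}(\xi_k-\ell_k)$. By \eqref{jet}, a subsequence converges off the axis, with two space derivatives. The limit satisfies the equation and the growth bound of Lemma \ref{linliou}, and its Hessian is nonzero somewhere at time $0$. If its time interval is bounded, its initial value is affine; we subtract this value and extend by zero to earlier times. In either case Lemma \ref{linliou} is contradicted.

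\emph{Existence.} The estimate is uniform on the segment from $A$ to $g^{-1}$, so by the method of continuity we may assume $A=g^{-1}$. Cutting off $w$ near $K$ increases $|w|_{\gamma-1}$ by a bounded factor, so by the estimate and a limit we may also assume that $w=0$ near $K$. Let $\xi$ be the finite energy solution of the heat equation. We must show that $\|\xi\|<\infty$ near $K$.

There, the equation is invariant under translations in $z$ and $t$, so all derivatives of $\xi$ in $z$ and $t$ are bounded, as in Lemma \ref{linliou}. By scaled interior estimates, they stay bounded after applying $\partial_\vartheta$ and $r\partial_r$ any number of times. The equation then shows that $\Delta_{C_\theta}\xi$ is bounded on each slice, together with these derivatives. Solving the radial equation for each Fourier mode gives
$$\xi=\big(b_0(z,t),\ b_2(z,t)re^{\I\vartheta}\big)+O(r^{1+\gamma})$$
with smooth $b_0,b_2$; for the modes with $|\nu|>1+\gamma$, a multiple of $r^{1+\gamma}$ is a barrier. Scaled interior estimates for the remainder give $\|\xi\|<\infty$.
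\end{proof}

\begin{corollary}\label{short}
For each initial section $\xi_0$ with $\|\xi_0\|<\infty$, equation \eqref{xi} has a solution of finite norm on some interval $[0,T]$.
\end{corollary}
\begin{proof}
Put $\xi=\xi_0+\zeta$ and $A=G^{-1}(\xi_0)$. The equation reads
$$L_A\zeta=(G^{ij}(\xi)-A^{ij})\nabla_i\nabla_j\zeta+G^{ij}(\xi)\nabla_i\nabla_j\xi_0+B(\xi).$$
If $\zeta(\cdot,0)=0$, then $|\zeta|+|\nabla\zeta|\le CT^{\gamma/2}\|\zeta\|$. By interpolation, $|\zeta|_0+|\nabla\zeta|_0\le o(1)\|\zeta\|$ as $T\to0$. So for small $T$, Proposition \ref{linear} turns the equation into a contraction on a large ball.
\end{proof}

\subsection{Curvature estimate}

\begin{lemma}\label{liou}
Let $f$ be an $\RR^3$-valued solution of \eqref{flow}, with $a=1$, for $t\in(-\infty,0]$, and suppose that $\Theta\le\pi/2-\delta$. Assume one of the following:
\begin{enumerate}[(1)]
\item the domain is $\RR^3$ and $|\nabla df|\le C$;
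\item the domain is $(C_\theta\smallsetminus\{0\})\times\RR$, the monodromy of $f$ is a rotation through $\beta$, and $|\nabla df|\le Cr^{\gamma-1}$.
\end{enumerate}
Then $f$ is affine and independent of $t$.
\end{lemma}
\begin{proof}
In case (1) put $\theta=2\pi$. Note that $df$ is bounded. Translate so that $f(0,0)=0$. In case (2), $f$ maps the axis to the axis of the rotation, so the length of the position vector $Y$ of the graph is well defined. Put
$$\Phi=(4\pi|t|)^{-3/2}e^{-|Y|^2/4|t|},\qquad \mathcal A(t)=\int_{\Gamma_t}\Phi\,d\mu.$$
The weighted monotonicity formula \cite{Hu,EH} says that
$$\frac d{dt}\int\Psi\Phi\,d\mu=\int\Big(L\Psi-\Psi\Big|H+\frac{Y^\perp}{2|t|}\Big|^2\Big)\Phi\,d\mu.$$
We use it for $\Psi=1$ and $\Psi=-\log(c_1c_2c_3)$. It remains valid in case (2), since $|H|+|\nabla\Psi|=O(r^{\gamma-1})$ and a cutoff at $r=\epsilon$ produces errors $O(\epsilon^\gamma)$.

The graph of an equivariant linear map is isometric to $C_\theta\times\RR$ and has Gaussian area $\theta/2\pi$. The graph of an equivariant affine map has Gaussian area at most $\theta/2\pi$. By \eqref{jet}, $\mathcal A(t)\to\theta/2\pi$ as $t\to0$. Hence $\mathcal A\ge\theta/2\pi$.

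By Corollary \ref{ineq}(1), $\int_{-\infty}^{-1}\int|\nabla df|^2\Phi\,d\mu\,dt<\infty$. Choose $t_k\to-\infty$ with $|t_k|\int|\nabla df|^2\Phi\,d\mu\to0$, and put $f_k(x)=|t_k|^{-1/2}f(|t_k|^{1/2}x,t_k)$. These maps are uniformly Lipschitz, and $f_k(0)$ is bounded because $\mathcal A(t_k)$ does not tend to $0$ along any subsequence. By the Poincar\'e inequality, a subsequence converges to an equivariant affine map, with $df_k$ converging almost everywhere. So $\lim\mathcal A(t_k)\le\theta/2\pi$.

Therefore $\mathcal A$ is constant and the flow is self-similar: $f(x,t)=|t|^{1/2}f(|t|^{-1/2}x,-1)$. Letting $t\to0$ and using \eqref{jet}, we see that $f(\cdot,-1)$ is linear.
\end{proof}

\begin{proposition}\label{extend}
Let $\xi$ solve \eqref{xi} on $[0,T)$, $T<\infty$, with finite norm on compact subintervals. If $\Theta\le\pi/2-\delta$ on $[0,T)$, then the solution extends past $T$.
\end{proposition}
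\begin{proof}
The distance function of $\HH^3$ is jointly convex, so $L\,\mathrm{dist}(f,f_0)\le|G^{ij}\nabla_i\nabla_jf_0|\le C$ where $f\ne f_0$. By Lemma \ref{max}, $\xi$ is bounded. Since $df$ is bounded, so is $\nabla\xi$.

Suppose that $r^{1-\gamma}|\nabla^2\xi|$ is unbounded. Choose $(x_k,t_k)$ at which its value $N_k\to\infty$ is at least half of its supremum over $M\times[0,t_k]$. Then $t_k\to T$. Put
$$r_k=r(x_k),\qquad d_k=\min\big\{r_k,\ |\nabla^2\xi(x_k,t_k)|^{-1}\big\}\to0.$$
Dilate domain and target by $1/d_k$, and time by $1/d_k^2$. By interior Schauder estimates, a subsequence converges smoothly off the axis to a flow as in Lemma \ref{liou}. We are in case (1) if $r_k/d_k\to\infty$, and otherwise we can arrange case (2). The limit is affine. So $d_k|\nabla^2\xi(x_k,t_k)|\to0$, which forces $d_k=r_k$ for large $k$. Moreover, the rescaled coefficients $G^{ij}$ converge to a constant rotation-invariant tensor.

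Now regard \eqref{xi} as a linear equation, and rescale $N_k^{-1}r_k^{-1-\gamma}(\xi-\ell_k)$ as in the proof of Proposition \ref{linear}. The contribution of $B$ tends to $0$, and the limit contradicts Lemma \ref{linliou}.

So $r^{1-\gamma}|\nabla^2\xi|$ is bounded. By Schauder estimates, $\|\xi\|$ is finite on $[0,T]$, and Corollary \ref{short} applies at time $T$.
\end{proof}

\section{Volume rigidity}\label{rigidity}

\subsection{Maps with bounded area distortion}
\begin{proof}[Proof of Theorem \ref{maps}]
Choose $a(0)<\kappa^{-1/2}$ so small that $\Theta\le\pi/4$ for $f_0$, and define $a(t)$ by
$$\frac d{dt}a^2=\frac12(1-\kappa a^2).$$
Then $a^{-2}$ decreases to $\kappa$. Start the flow at $f_0$. Let $[0,T)$ be a maximal interval on which it exists, with finite norm and $\sup\Theta<\pi/2$ on compact subintervals. Suppose that $T<\infty$.

By Corollary \ref{ineq}(1) and Lemma \ref{max}, $c_1c_2c_3$ has a positive lower bound on $[0,T)$. So $\phi_1$ stays away from $\pi/2$. For angles with $\Theta=\pi/2$, formula \eqref{key} and $R\ge-2\kappa$ give
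$$Z\le-\tfrac12c_1c_2c_3\,(a^{-2}-\kappa),$$
which is negative and bounded away from $0$. By continuity there is $\delta\in(0,\pi/4)$ such that $Z<0$ and $\phi_2>0$ wherever $\Theta>\pi/2-\delta$. Proposition \ref{evol}, Corollary \ref{ineq}(3) and Lemma \ref{max} now give $\Theta\le\pi/2-\delta$ on $[0,T)$. By Proposition \ref{extend} the flow continues past $T$, and $\Theta<\pi/2$ persists for a short time. This contradicts maximality.

Hence $T=\infty$, and \eqref{theta} gives $\sigma_2(df)<a(t)^{-2}$ for all $t$.
\end{proof}

\subsection{The inequality}
Let $g$ be hyperbolic. If all angles are positive, apply Theorem \ref{maps} with $\kappa=3$. By Lemma \ref{cone} and \eqref{amgm}, $|\Vol(\rho)|\le(1+\epsilon/3)^{3/2}\Vol(M,g)$ for all $\epsilon>0$.

Now suppose that there are cusps. A metric $dt^2+y(t)^{4/3}g_0$, with $g_0$ a flat metric on the torus, has scalar curvature $-\frac83y''/y$. The cusp is the case $y=e^{-3t/2}$, $t\ge0$. Replace it by
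$$y=e^{-3t/2}+\epsilon\,b(t)e^{3t/2},$$
where $b$ is a fixed cutoff with $b=0$ near $0$ and $b=1$ on $[1,\infty)$. Then $R\ge-6-O(\epsilon)$. The function $y$ has a minimum $2\sqrt\epsilon$, about which it is symmetric. Cut each cusp at this minimum. This gives a manifold $M_\epsilon$ of volume $\Vol(M,g)+o(1)$ whose boundary has area $o(1)$.

The double of $M_\epsilon$ carries a cone metric with positive angles, and $\rho$ pulls back to it by the folding map. Apply Theorem \ref{maps} to the double, and restrict the map to $M_\epsilon$. Lemma \ref{cone} gives $|\Vol(\rho)|\le\Vol(M,g)+o(1)$. This proves the inequality in Theorem \ref{main}.

\subsection{The case of equality}
Assume that all angles are positive and that equality holds. After conjugating by a reflection if necessary, $\Vol(\rho)=\Vol(M,g)$. Consider the flow above with $\kappa=3$. The Jacobian of $f(\cdot,t)$ is at most $1+o(1)$ and has mean $1$, so it tends to $1$ in $L^1$. Since $\sigma_2(df)\le3+o(1)$, the equality case of \eqref{amgm} shows that
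\begin{equation}\label{meas}
\mathrm{dist}(df,\mathrm{SO}(3))\to0\quad\text{in measure as }t\to\infty.
\end{equation}

Formula \eqref{firstvar} holds for $\Psi=1$ and $\Psi=\sum\phi_k^2$, by the cutoff used in Lemma \ref{liou}. The first choice bounds the volume of $\Gamma_t$, because $\int_0^\infty\dot a/a\,dt<\infty$. The second, with Corollary \ref{ineq}(2), then gives
$$\int_0^T\!\!\int_{\{\phi_1\le\pi/5\}}|\nabla df|^2\le C(1+T).$$
For large $t$, the set $\{\phi_1\le\pi/5\}$ contains the points where $df$ lies in a fixed neighborhood $U$ of $\mathrm{SO}(3)$, since $\arctan3^{-1/2}=\pi/6$. So there are $t_k\to\infty$ such that $f_k=f(\cdot,t_k)$ satisfies
\begin{equation}\label{H1}
\int_{\{df_k\in U\}}|\nabla df_k|^2\le C.
\end{equation}

Let $b$ be a smooth cutoff on matrices, depending only on the distance to $\mathrm{SO}(3)$, supported in $U$ and equal to $1$ near $\mathrm{SO}(3)$. Put $b_k=b(df_k)$. By \eqref{meas}, \eqref{H1} and the Cauchy-Schwarz inequality, $b_k\to1$ in measure and $\int|\nabla b_k|\to0$. Hence, in a coordinate ball, $b_k$ is positive on the whole segment $[x,y]$ for all pairs $(x,y)$ outside a set of measure $o(1)$. For such pairs, $\mathrm{dist}(f_k(x),f_k(y))\le C$. Compose $f_k$ with a suitable isometry $h_k$, and keep the name $f_k$. Then on each compact subset of $\widetilde M$, the maps $f_k$ are uniformly bounded outside a set of measure $o(1)$.

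For each smooth compactly supported function $F$ of the $1$-jet, $b_kF(f_k,df_k)$ is locally bounded in $W^{1,2}$. By Rellich's theorem, a subsequence of $(f_k,df_k)$ converges almost everywhere to a pair $(f,P)$, where $P$ is an orientation-preserving linear isometry at almost every point. For $F\in C_c^\infty(\HH^3)$, passing to the limit in
$$d\big(b_k\,F\circ f_k\big)=b_k\,dF\circ df_k+(F\circ f_k)\,db_k$$
gives $d(F\circ f)=dF\circ P$. So $f$ is locally Lipschitz and $df=P$. Such a map is a smooth local isometry \cite{KMS}, so $f$ is a developing map of $g$.

The convergence of the $1$-jets implies that $h_k\rho h_k^{-1}$ converges to the holonomy of $g$. That holonomy is irreducible \cite[Lemma 6.35]{We}. So $\rho$ is irreducible, its conjugacy class is closed, and it is conjugate to the holonomy. The converse was noted after Lemma \ref{cone}. This completes the proof of Theorem \ref{main}. \qed

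\section{Geometry of the potential functions of once-punctured torus bundles}\label{torus}

\subsection{Gluing equations and the potential function}
Let $\varphi\in\mathrm{SL}(2;\ZZ)$ be hyperbolic, acting linearly on the once-punctured torus. Its axis crosses Farey triangles $T_j$, $j\in\ZZ$, with $\varphi T_j=T_{j+N}$. Each vertex of these triangles lies to the \emph{left} or to the \emph{right} of the axis. In cyclic order, write
$$T_{j-1}=(d_j,r_j,l_j),\qquad T_j=(u_j,l_j,r_j),$$
with $l_j$ on the left and $r_j$ on the right. Each $T_j$ is an ideal triangulation of the torus, and the flip from $d_j$ to $u_j$ is a tetrahedron $\Delta_j$. These tetrahedra form the monodromy triangulation \cite{Gu}. The \emph{pivot} of $T_j$ is its vertex other than $u_j$ and $d_{j+1}$. Put $\epsilon_j=1$ if the pivot is on the left, and $\epsilon_j=-1$ otherwise. The index $j$ is a \emph{hinge} if $\epsilon_{j-1}\ne\epsilon_j$. Hinges exist because $\varphi$ is hyperbolic.

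A \emph{periodic edge weight system} \cite{BWY1} assigns weights $e^{2s_e}$ to the three edges $e$ of each $T_j$, periodically in $j$, so that across each flip, modulo $\pi\I$,
\begin{equation}\label{flip}
s'_u=-s_d,\qquad s'_l=s_l+\log(1+e^{2s_d}),\qquad s'_r=s_r-\log(1+e^{-2s_d}).
\end{equation}
The shapes $z_j=-e^{2s_{d_j}}$ then solve the edge equations and define a representation of $\pi_1(M_\varphi)$. The product $P$ of the three weights does not depend on $j$, and the commutator of two generators of the fiber group has trace $-P-P^{-1}$.

Fix $\eta\in[0,\pi)$. Given an $N$-periodic sequence $\zeta_j$ with $0<\Im\zeta_j<\pi/2$, define on $T_j$
\begin{equation}\label{s}
s_{u_j}=\zeta_j,\qquad s_{d_{j+1}}=-\zeta_{j+1},\qquad s_{\text{pivot}}=\tfrac12\I\eta-\zeta_j+\zeta_{j+1}.
\end{equation}
Then \eqref{flip} holds exactly, with principal logarithms, if and only if for all $j$
\begin{equation}\label{crit}
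2\log(2\cosh\zeta_j)=\epsilon_j\big(\tfrac12\I\eta-\zeta_j+2\zeta_{j+1}\big)-\epsilon_{j-1}\big(\tfrac12\I\eta+\zeta_j-2\zeta_{j-1}\big).
\end{equation}
In that case $\Im z_j>0$. Adding \eqref{flip} from the creation of an edge to its removal shows that the total angle around it is $2\pi$. The logarithmic holonomy of the puncture loop is $4\sum_es_e=2\I\eta$. So for $\eta>0$, the completion is a hyperbolic cone manifold of angle $2\eta$ \cite{Th}. Theorem \ref{bundles}(1) therefore amounts to solving \eqref{crit}.

With $\zeta_j=\I\alpha_j$, the equations \eqref{crit} are the critical point equations of
$$W(\alpha)=\sum_{j=1}^N\Big[\mathrm{li}_2\big(-e^{-2\I\alpha_j}\big)-\alpha_j^2+\frac{\epsilon_j}2\big(4\alpha_j\alpha_{j+1}-\alpha_j^2-\alpha_{j+1}^2+\eta(\alpha_j-\alpha_{j+1})\big)\Big].$$
For $\varphi=LR$, this is the potential $f_1+f_2$ of \cite{PW}, up to a constant.

\subsection{Angle structures}
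We adapt the coordinates of \cite{Gu}. Put $w_j=2\,\Im\zeta_j$. The dihedral angles of $\Delta_j$ are $\pi-w_j$ along $d_j$ and $u_j$, an angle $x_j$ along the pivot of $T_{j-1}$, and $y_j=w_j-x_j$. The imaginary part of \eqref{crit} says that
\begin{equation}\label{angles}
\begin{array}{lll}
2x_j=2w_j-w_{j-1}-w_{j+1}, & 2y_j=w_{j-1}+w_{j+1} & \text{if $j$ is not a hinge},\\[2pt]
2x_j=w_j+w_{j+1}-w_{j-1}+\eta,\quad & 2y_j=w_j+w_{j-1}-w_{j+1}-\eta\quad & \text{if $j$ is a hinge}.
\end{array}
\end{equation}
Let $\mathcal P_\eta\subset\RR^N$ be the open polytope of those $w$ for which all these angles are positive. Let $V$ be the sum of the volumes of the ideal tetrahedra with these angles. It is continuous and concave on $\overline{\mathcal P}_\eta$, with negative definite Hessian on $\mathcal P_\eta$. The angles of $\Delta_j$ determine $\zeta_j$, and differentiating the Lobachevsky function gives
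$$\frac{\partial V}{\partial w_j}=\log|2\cosh\zeta_j|+\Re\Big(\frac{\epsilon_{j-1}+\epsilon_j}2\zeta_j-\epsilon_{j-1}\zeta_{j-1}-\epsilon_j\zeta_{j+1}\Big).$$
So solutions of \eqref{crit} correspond to critical points of $V$ in $\mathcal P_\eta$.

Gu\'eritaud \cite{Gu} proved that there is a critical point $w^0\in\mathcal P_0$, which gives the complete structure. The point $w_j=(1-\eta/\pi)w_j^0+\eta$ lies in $\mathcal P_\eta$, so $\mathcal P_\eta$ is nonempty.

\begin{lemma}\label{flat}
Let $0<\eta<\pi$, and let $w$ maximize $V$ on $\overline{\mathcal P}_\eta$. If $\Delta_j$ has a zero angle, then $j$ is a hinge, $w_j=0$ and $w_{j-1}=w_{j+1}+\eta$. Moreover, $\Delta_{j\pm1}$ have no zero angle.
\end{lemma}
\begin{proof}
As in \cite{Gu}, a tetrahedron with exactly one zero angle would give $V$ derivative $+\infty$ towards $\mathcal P_\eta$. So a tetrahedron with a zero angle has angles $0,0,\pi$, and $w_j\in\{0,\pi\}$.

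Suppose that $w_j=0$. If $j$ is not a hinge, then $w_{j+1}=0$. Continuing to the next hinge $h$, we get $w_{h-1}=w_h=0$, and so $y_h<0$. Hence $j$ is a hinge, and $x_j=0$ gives $w_{j-1}=w_{j+1}+\eta$. In particular, two consecutive $w_j$ cannot vanish.

It remains to exclude $w_j=\pi$. Let $j$ be a hinge. Then $x_j\ge\eta/2$, so $x_j=\pi$. Thus $\Delta_j$ fills the whole angle $2\pi$ around the pivot of $T_{j-1}$, which is $d_{j+1}$. So $w_{j+1}=\pi$, and $\Delta_{j-1}$ has a zero angle. But $y_j=0$ gives $w_{j-1}=\eta\notin\{0,\pi\}$, a contradiction. Now suppose that $j$ is not a hinge. If $y_j=0$, then $w_{j-1}=0$ and $w_{j-2}=\pi+\eta$, which is impossible. So $x_j=0$ and $w_{j+1}=\pi$. Continuing, we reach a hinge with $w=\pi$, which was excluded.
\end{proof}

\subsection{Traces}
We rule out flat hinges by following the traces of simple closed curves. For a triangle $(a,b,c)$ in cyclic order, the curve disjoint from the edge $a$ has trace
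\begin{equation}\label{trace}
\tau(a)=e^{s_b+s_c}+e^{-s_b-s_c}+e^{s_b-s_c}.
\end{equation}
When \eqref{flip} holds exactly, this is independent of the triangle. With \eqref{s}, the numbers $\tau(a)$ form a Markoff map (see \cite{Bo} for $\eta=0$):
\begin{equation}\label{markoff}
\tau(d)+\tau(u)=\tau(l)\tau(r),\qquad \tau(d)\tau(u)=\tau(l)^2+\tau(r)^2-\mu,\qquad \mu=2-2\cos\eta\in[0,4).
\end{equation}
Say that the traces are \emph{separated} if the right vertices have traces in the open first quadrant and the left vertices have traces in the open fourth quadrant.

Let $e$ be a left vertex. Its neighbors in the triangles $T_j$ are, in order, a left vertex $e_{-1}$, right vertices $e_0,\dots,e_k$ with $k=k(e)\ge0$, and a left vertex $e_{k+1}$. Put $\tau=\tau(e)$ and $\tau_i=\tau(e_i)$. For $0\le i\le k$ we have $\tau_{i-1}+\tau_{i+1}=\tau\tau_i$. Multiplying by $\bar\tau_i$ and summing gives
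\begin{equation}\label{wronsk}
\Im(\bar\tau_k\tau_{k+1})-\Im(\bar\tau_{-1}\tau_0)=\Im\tau\sum_{i=0}^k|\tau_i|^2.
\end{equation}
Statements about right vertices follow by symmetry and complex conjugation.

\begin{lemma}\label{base}
At $\eta=0$, the traces are separated.
\end{lemma}
\begin{proof}
The traces are nonzero, since the representation is faithful. By \eqref{trace}, $\tau(r_j)=e^{\zeta_j}\tau(l_j)$, so $\arg(\tau(r_j)/\tau(l_j))\in(0,\pi/2)$. Hence the left side of \eqref{wronsk} is negative, and $\Im\tau(l_j)<0<\Im\tau(r_j)$. Together, these two facts place the traces in the required quadrants.
\end{proof}

\begin{lemma}\label{strict}
Let $\zeta$ solve \eqref{crit} with $0\le\Im\zeta_j<\pi/2$ and $\sum D(z_j)>0$. If the traces lie in the closures of their quadrants, then they are separated.
\end{lemma}
\begin{proof}
Suppose first that $\tau$ is real. In \eqref{wronsk} we have $\Im(\bar\tau_k\tau_{k+1})\le0\le\Im(\bar\tau_{-1}\tau_0)$, so both vanish. By the recurrence, all $\tau_i$ lie on one real line through $0$. By \eqref{markoff},
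\begin{equation}\label{conic}
\tau_0^2+\tau_1^2-\tau\tau_0\tau_1=\mu-\tau^2.
\end{equation}
If the line is neither $\RR$ nor $\I\,\RR$, both sides vanish; then $\tau^2<4$ and $\tau_0=\tau_1=0$. So in all cases $\tau_0$ and $\tau_1$ are both real or both imaginary. The representation of the fiber group is irreducible, since $\mu\ne4$, and it is therefore conjugate in $\PSL$ to its complex conjugate. Its centralizer is finite, so the same is true on a finite cyclic cover of $M_\varphi$. This forces the volume to vanish, a contradiction. Hence no trace is real.

Suppose next that $\tau=-s\I$ with $s>0$. If $k\ge2$, then $\tau_0+\tau_2=\tau\tau_1$. The left side has positive imaginary part and the right side does not.

If $k=0$, then $\tau_{-1}\tau_1=\tau_0^2-s^2-\mu$. The left side has imaginary part $\le0$ and the right side $\ge0$, so $\tau_0$ is imaginary. But $k(e_0)\ge2$, which was just excluded.

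If $k=1$, put $v=\tau_1/\tau_0$. Dividing \eqref{conic} by $\tau_0\tau_1$ gives $\Im(v+v^{-1})\le-s$. On the other hand, $\tau_{-1}/\tau_0=\tau-v$ and $\tau_2/\tau_1=\tau-v^{-1}$ lie in the closed lower half-plane, so $\Im v^{\pm1}\ge-s$. The numbers $\Im v$ and $\Im v^{-1}$ have opposite signs or both vanish. So their sum exceeds $-s$, a contradiction.
\end{proof}

\subsection{Geometric triangulations and maximal volume}

\begin{proof}[Proof of Theorem \ref{bundles}]
(1) Let $J\subset[0,\pi)$ be the set of $\eta$ for which $V$ has a critical point in $\mathcal P_\eta$ with separated traces. It contains $0$ by Lemma \ref{base}, and it is open by the implicit function theorem. To see that it is closed, let $\eta_k\in J$ converge to $\eta\in(0,\pi)$. A subsequence of the critical points converges to a maximum $w$ of $V$ on $\overline{\mathcal P}_\eta$.

We claim that all $\zeta_j$ converge. This is clear when $\Delta_j$ has no zero angle at $w$. If $w_h=0$, equation \eqref{crit} for $j=h+1$ expresses $\zeta_h$ in terms of $\zeta_{h+1}$ and $\zeta_{h+2}$, and $\zeta_{h+1}$ converges by Lemma \ref{flat}. A chain $w_h=w_{h+2}=\dots=0$ must end, since $w_{h+1},w_{h+3},\dots$ drop by $\eta$ at each step. The claim follows by induction along the chain. The limit solves \eqref{crit} and has volume $V(w)>0$, so its traces are separated by Lemma \ref{strict}.

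Suppose that $w_h=0$. On $T_h=(u,l,r)$ the number $s_u$ is real. By Lemma \ref{flat} and \eqref{s}, the imaginary parts of $s_l$ and $s_r$ are $-w_{h+1}/2$ and $w_{h-1}/2$ in some order. Put $S=2\cosh(s_u)e^{\Re s_r}-e^{-s_u-\Re s_r}$. Since $\Re(s_u+s_l+s_r)=0$, formula \eqref{trace} gives
$$\Im\tau(l)=S\sin(\Im s_r),\qquad \Im\tau(r)=-e^{s_u}S\sin(\Im s_l).$$
The product of these numbers is nonnegative, which contradicts separation. So $w\in\mathcal P_\eta$ and $\eta\in J$. Therefore $J=[0,\pi)$.

(2) The involution $\iota=-\mathrm{Id}$ commutes with $\varphi$. It acts on each $\Delta_j$ by a half-turn, so it is an isometry of $M_{\varphi,2\eta}$, and it rotates through $\eta$ about the singular geodesic. The quotient is a closed hyperbolic cone manifold, singular along a link. Its angle is $\eta$ along one component and $\pi$ along the others.

Let $\rho$ be the representation of a periodic edge weight system with $P=e^{\I\eta}$, and lift the images of two generators of the fiber group to $A,B\in\SL$. Then $\Tr[A,B]=-2\cos\eta\ne2$. So $AB-BA$ has a multiple $Y\in\SL$, which satisfies
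$$Y^2=-\mathrm{Id},\qquad YAY^{-1}=A^{-1},\qquad YBY^{-1}=B^{-1}.$$
It is determined up to sign by the last two equations, and does not depend on the lifts. Thus $Y$ gives a canonical extension of $\rho$ to the orbifold group of the fiber modulo $\iota$. Being canonical, the extension is compatible with the monodromy, and we obtain a representation $\rho'$ of the orbifold group of $M_\varphi/\iota$.

The meridians of angle $\pi$ map to conjugates of the half-turns $Y$, $AY$ and $BY$. The remaining meridian maps to a conjugate of $(ABY)^{\pm1}$. Since $(ABY)^2=-[A,B]$ has trace $2\cos\eta$, this is a rotation through $\eta$. So Theorem \ref{main} applies to $\rho'$. A map given by Theorem \ref{maps} for $\rho'$ lifts to $M_\varphi$, so Lemma \ref{cone} gives $\Vol(\rho)=2\Vol(\rho')$. Hence
$$\sum_jD(z_j)=\Vol(\rho)\le\Vol(M_{\varphi,2\eta}).$$

If equality holds, $\rho$ is the holonomy of the cone structure. The edge weights are determined by $\rho$ and a choice of one of the two fixed points of the peripheral group. These choices give $P=e^{\pm\I\eta}$, so $P$ selects the system of (1).
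\end{proof}

\section{Cone angles larger than $\pi$}\label{large}

Let $\Sigma$ be any punctured surface. A class $\varepsilon\in H^1(\Sigma;\ZZ/2)$ twists a character $\chi$ to $\varepsilon\chi=(-1)^\varepsilon\chi$, and puncture weights $p$ to $(\varepsilon p)_v=(-1)^{\varepsilon(\mu_v)}p_v$. The following symmetry is related to the parity phenomenon that Baseilhac and Ben Aribi \cite{BB} found for quantum hyperbolic invariants.

\begin{lemma}\label{twist}
If $\varepsilon$ is $\varphi$-invariant, then $|\Tr\,\Lambda^q_{\varphi,\varepsilon\chi,\varepsilon p}|=|\Tr\,\Lambda^q_{\varphi,\chi,p}|$.
\end{lemma}
\begin{proof}
The skein relations preserve homology classes modulo $2$. So $[L]\mapsto(-1)^{\varepsilon(L)}[L]$ is an automorphism of the skein algebra, and it commutes with $\varphi$. An irreducible representation has character $\chi$ when the Chebyshev polynomial $T_n$ of each simple closed curve $c$ acts by $-\Tr\,\chi(c)$, and $p_v$ is the scalar by which $\mu_v$ acts \cite{BW}. Since $T_n$ is odd, composing with the automorphism changes $(\chi,p)$ to $(\varepsilon\chi,\varepsilon p)$. It does not change the intertwiner.
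\end{proof}

\begin{proof}[Proof of Theorem \ref{false}]
Take a pseudo-Anosov map of a closed surface of the given genus. Pass to a power with two fixed points, and remove them to get $\Sigma$. Let $\varphi$ be a further power that acts trivially on $H^1(\Sigma;\ZZ/2)$. Choose a class $\varepsilon$ that is nonzero on both puncture loops.

This class defines a closed double cover branched over the two points, and $\varphi$ lifts to a pseudo-Anosov map that commutes with the covering involution. The mapping torus of the lift is hyperbolic \cite{Th2}, and by the orbifold theorem \cite{BLP} so is its quotient by the involution. Thus $M_\varphi$ has a hyperbolic cone structure with angles $(\pi,\pi)$. By \cite{HK}, it lies in a smooth family with angles $(\pi+s,\pi+s)$ for $|s|$ small. By the Schl\"afli formula, the derivative of the volume in $s$ is minus half the length of the singular link. Rotations through $\pi+s$ and $\pi-s$ are conjugate, so (1) follows.

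For (2), fix $\chi$ and $h_v$, and choose $m_v>0$ with $4\pi m_v/n\to\pi+s$. The character $\varepsilon\chi$ has the same projection to $\PSL$ as $\chi$, so it is generic when $\chi$ is. Since $\varepsilon$ extends to $M_\varphi$, twisting also preserves the property of lying in the component of a hyperbolic character. Put
$$h'_v=h_v+\pi\I,\qquad m'_v=m_v-\frac{n+1}2.$$
These are allowed data for $\varepsilon\chi$. By \eqref{weights}, they give the puncture weights $-p_v$ and the cone angles $\pi-s$. By Lemma \ref{twist}, the two sequences of invariants coincide for every $n$. Conjecture \ref{conj} assigns them the two different volumes of (1), so it fails for one of them.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AST} I. Agol, P. Storm and W. Thurston, \emph{Lower bounds on volumes of hyperbolic Haken 3-manifolds}, J. Amer. Math. Soc. 20 (2007).
\bibitem{BB} S. Baseilhac and F. Ben Aribi, \emph{Volume Conjecture and quantum hyperbolic invariants: the figure eight knot complement}, arXiv:2604.16077.
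\bibitem{BLP} M. Boileau, B. Leeb and J. Porti, \emph{Geometrization of 3-dimensional orbifolds}, Ann. of Math. 162 (2005).
\bibitem{BW} F. Bonahon and H. Wong, \emph{Representations of the Kauffman bracket skein algebra I}, Invent. Math. 204 (2016).
\bibitem{BWY1} F. Bonahon, H. Wong and T. Yang, \emph{Asymptotics of quantum invariants of surface diffeomorphisms I}, arXiv:2112.12852.
\bibitem{BWY2} F. Bonahon, H. Wong and T. Yang, \emph{Asymptotics of quantum invariants of surface diffeomorphisms II}, arXiv:2203.05730.
\bibitem{Bo} B. Bowditch, \emph{Markoff triples and quasifuchsian groups}, Proc. London Math. Soc. 77 (1998).
\bibitem{Da} J. Danciger, \emph{Ideal triangulations and geometric transitions}, J. Topol. 7 (2014).
\bibitem{Du} N. Dunfield, \emph{Cyclic surgery, degrees of maps of character curves, and volume rigidity for hyperbolic manifolds}, Invent. Math. 136 (1999).
\bibitem{EH} K. Ecker and G. Huisken, \emph{Mean curvature evolution of entire graphs}, Ann. of Math. 130 (1989).
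\bibitem{Fr} S. Francaviglia, \emph{Hyperbolic volume of representations of fundamental groups of cusped 3-manifolds}, Int. Math. Res. Not. (2004).
\bibitem{FK} S. Francaviglia and B. Klaff, \emph{Maximal volume representations are Fuchsian}, Geom. Dedicata 117 (2006).
\bibitem{GY} S. Garoufalidis and T. Yu, \emph{On the Bonahon-Wong-Yang invariants of pseudo-Anosov maps}, arXiv:2501.00250.
\bibitem{Gu} F. Gu\'eritaud, with an appendix by D. Futer, \emph{On canonical triangulations of once-punctured torus bundles and two-bridge link complements}, Geom. Topol. 10 (2006).
\bibitem{HPS} M. Heusener, J. Porti and E. Su\'arez, \emph{Regenerating singular hyperbolic structures from Sol}, J. Differential Geom. 59 (2001).
\bibitem{HK} C. Hodgson and S. Kerckhoff, \emph{Rigidity of hyperbolic cone-manifolds and hyperbolic Dehn surgery}, J. Differential Geom. 48 (1998).
\bibitem{Hu} G. Huisken, \emph{Asymptotic behavior for singularities of the mean curvature flow}, J. Differential Geom. 31 (1990).
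\bibitem{KMW} E. Kalfagianni, S. Marasinghe and K. H. Wong, \emph{Asymptotics of Turaev-Viro invariants and $\mathrm{PSL}_2(\CC)$-representation volumes}, arXiv:2612.03121.
\bibitem{Ko} S. Kojima, \emph{Deformations of hyperbolic 3-cone-manifolds}, J. Differential Geom. 49 (1998).
\bibitem{KMS} R. Kupferman, C. Maor and A. Shachar, \emph{Reshetnyak rigidity for Riemannian manifolds}, Arch. Ration. Mech. Anal. 231 (2019).
\bibitem{LTW} M.-C. Lee, L.-F. Tam and J. Wan, \emph{Rigidity of area non-increasing maps}, arXiv:2312.10940.
\bibitem{PW} T. Pandey and K. H. Wong, \emph{Generalized Bonahon-Wong-Yang volume conjecture of quantum invariants of surface diffeomorphisms I: the figure eight knot complement}, arXiv:2402.04483.
\bibitem{Si} L. Simon, \emph{Schauder estimates by scaling}, Calc. Var. Partial Differential Equations 5 (1997).
\bibitem{Th} W. Thurston, \emph{The geometry and topology of three-manifolds}, Princeton lecture notes, Chapter 4.
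\bibitem{Th2} W. Thurston, \emph{Hyperbolic structures on 3-manifolds, II}, arXiv:math/9801045.
\bibitem{TW} M.-P. Tsui and M.-T. Wang, \emph{Mean curvature flows and isotopy of maps between spheres}, Comm. Pure Appl. Math. 57 (2004).
\bibitem{Wa} M.-T. Wang, \emph{Long-time existence and convergence of graphic mean curvature flow in arbitrary codimension}, Invent. Math. 148 (2002).
\bibitem{We} H. Weiss, \emph{Local rigidity of 3-dimensional cone-manifolds}, J. Differential Geom. 71 (2005); arXiv:math/0504114.
\bibitem{XY} Y. L. Xin and L. Yang, \emph{Mean curvature flow via convex functions on Grassmannian manifolds}, arXiv:0807.1440.
\end{thebibliography}

\end{document}
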